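\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\su}{\mathsf u}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Energy cascade for the $\phi^4$-model]{Energy cascade and polynomial growth of Sobolev norms for the $\phi^4$-model on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the $\phi^4$-model on a circle has smooth solutions whose higher Sobolev norms grow like a power of time. For almost every period, every energy above that of the state $\phi=0$, and every $\alpha<\frac12$ close to $\frac12$, we construct a $C^\infty$ solution whose $H^s$ norm is comparable to $t^{\alpha(s-1)}$ for all $s\ge1$ and all $t\geq1$. The cascade is complete: all the energy in excess of that of $\phi=0$ escapes to infinite frequency. The proof uses the spatially constant homoclinic loops of the equation to drive a chain of three-wave interactions along the Fibonacci frequencies.
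\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model}
We study the long time behavior of real solutions of the $\phi^4$-equation
\begin{equation}\label{phi4}
\partial_t^2\phi-\partial_x^2\phi=\phi-\phi^3,\qquad t\in\R,\ x\in\T_L:=\R/L\Z .
\end{equation}
Up to a scaling, this is the first member of the $\phi^{4n}$-family considered by G.~Chen and Palacios \cite{CP}. We write $\vec\phi=(\phi,\partial_t\phi)$ and denote by $\av\cdot$ the average over $\T_L$. The conserved energy
\[
\mathcal E(\vec\phi):=\big\langle\tfrac12\phi_t^2+\tfrac12\phi_x^2-\tfrac12\phi^2+\tfrac14\phi^4\big\rangle
\]
controls the $H^1\times L^2$ norm. Hence solutions are global, and they are smooth if their data are.

The orbital stability and instability results of \cite{Pa,CP} take place in the energy space. They do not say what becomes of a solution in the long run, nor at which scales its energy is stored. On the circle the energy cannot disperse, and for a non-integrable equation one expects that it can migrate to higher and higher frequencies. Bourgain \cite{Bo2} asked whether Hamiltonian PDEs on compact domains have orbits that are unbounded in higher Sobolev norms, and how fast these norms can grow. For the sine-Gordon equation, the formal limit of the $\phi^{4n}$-models, the higher conservation laws exclude such growth.

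Polynomial upper bounds, and an example of growth for a wave equation with a spectrally modified Laplacian, go back to \cite{Bo1}. Large but finite growth for the cubic Schr\"odinger equation on $\T^2$ was obtained in \cite{CKSTT,GK}. Unbounded orbits were found for modified Schr\"odinger equations \cite{Ha}, on $\R\times\T^2$ \cite{HPTV} and for the Szeg\H o equation \cite{GG}. Very recently, X.~Chen obtained unbounded orbits for the cubic half-wave equation on the circle, in $H^s$ with $\frac12<s<\frac32$ \cite{Ch1}, and for the cubic Schr\"odinger equation on $\T^2$ \cite{Ch2}. For the latter he has announced a smooth solution with power growth along a sequence of times \cite{Ch3}. These constructions rest on exact resonances, which come from a linear dispersion law or from two-dimensional geometry.

For Klein-Gordon equations on the circle, the results we have found in the literature point in the opposite direction. Small smooth solutions are stable for very long times for almost every mass \cite{Ba}. Bounded exchanges of energy for the wave equation on $\T^2$ are studied in \cite{GGMP}. The work closest to our setting is that of Gr\'ebert, J\'ez\'equel and Thomann \cite{GJT}, who constructed solutions of \eqref{phi4} that follow once the homoclinic orbit
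\[
h(t):=\sqrt2\,\operatorname{sech}t .
\]

\subsection{Main results}
We call $L$ \emph{Diophantine} if for every $d$ there is $B_d$ such that $|f(2\pi/L)|\ge H^{-B_d}$ for all $H\ge2$ and all nonzero integer polynomials $f$ of degree at most $d$ with coefficients bounded by $H$. Almost every $L$ is Diophantine. So is every algebraic $L>0$, by Mahler's transcendence measure for $\pi$ (see \cite{Ma} and \cite[Chapter 3]{Bu}).

\begin{thm}[Polynomial growth of Sobolev norms]\label{MT1}
Let $L$ be Diophantine. There is $\alpha_0<\frac12$ such that, for every $\alpha\in(\alpha_0,\frac12)$ and every $E>0$, equation \eqref{phi4} has a solution $\phi\in C^\infty(\R\times\T_L)$ of energy $E$ with the following property. For every real $s\ge1$ there are $c_s,C_s>0$ such that
\[
c_s\,t^{\alpha(s-1)}\le\|\vec\phi(t)\|_{H^s\times H^{s-1}}\le C_s\,t^{\alpha(s-1)}\qquad\text{for all }t\ge1 .
\]
\end{thm}

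\begin{thm}[Complete energy cascade]\label{MT2}
The solution of Theorem \ref{MT1} can be chosen so that, as $t\to+\infty$, its average $y=\av\phi$ satisfies
\[
\|\phi(t)-y(t)\|_{L^\infty}\to0,\qquad \tfrac12\dot y^2-\tfrac12y^2+\tfrac14y^4\to0 ,
\]
and, for every fixed $\Lambda$, its projection $\phi_{>\Lambda}$ on the frequencies above $\Lambda$ satisfies
\[
\tfrac12\big\langle(\partial_t\phi_{>\Lambda})^2+(\partial_x\phi_{>\Lambda})^2\big\rangle\to E .
\]
\end{thm}

\begin{rem}
In particular, the orbit is not precompact in the energy space, and no conserved quantity of \eqref{phi4} can control a Sobolev norm above the energy. The same solutions live on every product $\T_L\times M$ with $M$ compact.
\end{rem}

\begin{rem}
A power law is the right scale. For $s\ge2$, the energy estimate and interpolation show that the $H^s\times H^{s-1}$ norm $Y$ of any smooth solution obeys $\dot Y\lesssim Y^{(s-2)/(s-1)}$. Thus $Y\lesssim t^{s-1}$. We do not determine the optimal exponent. We also do not treat the $\phi^{4n}$-models with $n\ge2$, since we use that the linearization around $h$ is reflectionless.
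\end{rem}

Let us describe the proof. The average of our solution makes infinitely many excursions along $\pm h$. Each one gives the other modes a small kick, generated by a cubic Hamiltonian, and we are free to choose its sign. A pattern of signs that oscillates at the right frequency makes a prescribed three-wave interaction resonant. We work backwards in time and convert waves with Fibonacci frequencies $(F_{\ell+1},F_\ell)$ into waves with frequencies $(F_\ell,F_{\ell-1})$.

There are two main difficulties. First, an excursion returns to the saddle only if it takes place at a zero of a Melnikov function. We keep a small amount of energy in the first two modes, so that these zeros are frequent, and we prove a sampling inequality showing that the restriction costs almost nothing. Second, the excursions excite unwanted harmonics, which would destroy smoothness. We remove them at each stage by further three-wave interactions.

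Several ideas are borrowed. Steering an orbit by homoclinic excursions comes from Arnold diffusion \cite{Ar,GT,GLS}, and Section \ref{loops} is a version of Lin's method \cite{Li}. Creating a resonance by alternating the sign of a coupling is the quasi-phase matching of nonlinear optics \cite{ABDP}. Fibonacci chains of triads appear in the model of \cite{VSF}. Our sampling inequality is in the spirit of \cite{MM}, and the final compactness argument follows \cite{Me}.

\subsection{Organization of this paper}
Section \ref{spec} contains the spectral analysis along $h$ and fixes the norms. In Section \ref{loops} we construct one excursion. In Section \ref{choice} we show how to choose excursions so as to imitate a given control. In Section \ref{stage} we carry out one stage of the cascade, and in Section \ref{end} we prove the theorems.

\section{Spectral analysis along the homoclinic orbit}\label{spec}

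We consider only solutions that are even in $x$. Replacing $L$ by $L/N$ with $N$ a large integer, we may assume that $\kappa:=2\pi/L$ is as large as we wish. Note that $\kappa$ is transcendental. Write $\phi=y(t)+v(t,x)$ with $\av v=0$, and set $D=(-\partial_x^2-1)^{1/2}$ on functions of mean zero. Then \eqref{phi4} reads
\begin{align}
\ddot y-y+y^3&=-3y\av{v^2}-\av{v^3},\label{eqy}\\
\ddot v+D^2v+3y^2v&=-(3yv^2+v^3)^\perp,\label{eqv}
\end{align}
where $f^\perp=f-\av f$. We describe $V=(v,\dot v)$ by coordinates $z=(z_k)_{k\ge1}$:
\[
v=2\sum_k\omega_k^{-1/2}\operatorname{Re}z_k\cos\kappa kx,\quad \dot v=2\sum_k\omega_k^{1/2}\operatorname{Im}z_k\cos\kappa kx,\quad \omega_k=\sqrt{\kappa^2k^2-1}.
\]
With $I_k=|z_k|^2$ we have $\mathcal E=\frac12(\dot y^2-y^2)+\sum\omega_kI_k+\frac14\av{\phi^4}$.

\subsection{The cubic interaction}
The equation $\ddot f+(\omega^2+3h^2)f=0$ has the solution
\[
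f_\omega(t)=e^{-i\omega t}\,\frac{3\tanh^2t+3i\omega\tanh t-1-\omega^2}{(1-i\omega)(2-i\omega)} .
\]
It behaves like $e^{-i\omega t}$ at $-\infty$ and like $e^{-i\omega t-i\vartheta(\omega)}$ at $+\infty$, where $\vartheta(\omega)=2\arctan\frac1\omega+2\arctan\frac2\omega$. Thus there is no reflected wave. Over a time interval of length $T$ containing one excursion, the mode $k$ turns by the angle
\[
\psi_k:=\omega_kT+\vartheta(\omega_k)=T\kappa k-\frac{T-12}{2\kappa k}+O(Tk^{-3}).
\]
For an excursion centered at time $\tau$, put
\[
v_1=2\operatorname{Re}\sum_k\omega_k^{-1/2}z_ke^{-i\omega_k\tau}f_{\omega_k}(t-\tau)\cos\kappa kx,\qquad
\mathcal L(\tau,z)=\int_\R h(t-\tau)\av{v_1^3}\,dt,
\]
\[
X_k=-i\partial_{\bar z_k}\mathcal L,\qquad M=2\operatorname{Re}\sum_k\omega_k\bar z_kX_k,\qquad N=2\operatorname{Re}(\bar z_1X_1-\bar z_2X_2).
\]
A \emph{triad} is a triple of positive integers, one of which is the sum of the other two. With $z^+=z$ and $z^-=\bar z$, the function $\mathcal L$ is the sum, over ordered triads and signs $\epsilon_i$, of the \emph{monomials}
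\[
c\,e^{-i\Omega\tau}\prod_{i=1}^3\omega_{k_i}^{-1/2}z_{k_i}^{\epsilon_i},\qquad
\Omega=\sum_i\epsilon_i\omega_{k_i},\qquad c=\frac14\int_\R h\prod_{i=1}^3f_{\epsilon_i\omega_{k_i}}\,dt .
\]
It follows that $M=-\partial_\tau\mathcal L$. We also put $\Psi=\sum\epsilon_i\psi_{k_i}$ and $G=\sum\epsilon_i/k_i$. A monomial is \emph{slow} if $\sum\epsilon_ik_i=0$. If $j$ is its smallest index, a slow monomial satisfies
\begin{equation}\label{slow}
\frac1j\le|G|\le\frac2j,\qquad |\Omega|\asymp\frac1j,\qquad \Psi=-\frac{T-12}{2\kappa}G+O(Tj^{-3}),
\end{equation}
while every other monomial has $|\Omega|\ge\kappa j$.

\begin{lem}\label{coef}
We have $|c|\le Ce^{-|\Omega|}$ with an absolute constant $C$. Moreover, $|c|\ge1$ for slow monomials, and $c\ne0$ for the monomial $z_1^2z_2$.
\end{lem}
\begin{proof}
The first bound follows by shifting the contour to $|\operatorname{Im}t|=1$. For slow monomials, $c=\frac14\int h+O(\kappa^{-1})$, and $\frac14\int h=\pi\sqrt2/4>1$.

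Each function $\operatorname{sech}\cdot\tanh^m$ is a combination of derivatives of $\operatorname{sech}$ with rational coefficients. Hence $c$ equals $\pi\sqrt2\operatorname{sech}(\pi\Omega/2)$ times a rational function of the $\epsilon_i\omega_{k_i}$ with coefficients in $\mathbb Q(i)$. This function is nonzero at $(\omega_1,\omega_1,-\omega_2)$, which is slow. Since $\kappa$ is transcendental, $\omega_2\mapsto-\omega_2$ is an automorphism of $\mathbb Q(i,\kappa,\omega_1,\omega_2)$ fixing the other generators. So the function is nonzero at $(\omega_1,\omega_1,\omega_2)$ as well.
\end{proof}

Let $M_0$ and $N_0$ be the contributions of the triad $(1,1,2)$ to $M$ and $N$. With $\theta_k(\tau)=\omega_k\tau-\arg z_k$ and $\theta=(\theta_1,\theta_2)$, they have the form
\[
M_0=|z_1|^2|z_2|\,m(\theta(\tau)),\qquad N_0=|z_1|^2|z_2|\,m_*(\theta(\tau)),
\]
where
\[
m=\operatorname{Re}\big[e^{-i\theta_2}(a_-e^{2i\theta_1}+a_0+a_+e^{-2i\theta_1})\big].
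\]
The function $m_*$ has the same form, with $a_\pm$ replaced by $\rho_\pm a_\pm$, where $\rho_+=(2\omega_1+\omega_2)^{-1}>0$ and $\rho_-=3(2\omega_1-\omega_2)^{-1}<0$. By Lemma \ref{coef}, $a_\pm\ne0$, and $a_0/a_-$, $a_+/a_-$ are exponentially small in $\kappa$. Therefore $\Gamma=\{m=0\}\subset\T^2$ is a smooth curve transversal to $\omega:=(\omega_1,\omega_2)$, and $m$ has four zeros in $\theta_1$ for each $\theta_2$.

Every monomial on a triad other than $(1,1,2)$ has
\begin{equation}\label{clock}
\Omega=\nu\cdot\omega+\rho,\qquad \nu\in\mathcal N:=\{\nu\in\Z^2:|\nu_1|\le1,\ |\nu_2|\le2\},
\end{equation}
where $\rho$ is a sum of at most three numbers $\pm\omega_k$ with $k\ge3$.

\begin{lem}\label{indep}
The functions $e_\nu:=e^{i\nu\cdot\theta}$, $\nu\in\mathcal N$, and $e_*:=m_*$ are linearly independent on $\Gamma$.
\end{lem}
\begin{proof}
Suppose that $f=c_*m_*+\sum c_\nu e_\nu$ vanishes on $\Gamma$. It has degree at most two in $\theta_1$, so $f=c(\theta_2)m$. Compare the coefficients of $e^{\pm2i\theta_1}$. If $c_*\ne0$, we find that
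\[
(\rho_-a_-e^{-i\theta_2}+\rho_+\bar a_+e^{i\theta_2})/(a_-e^{-i\theta_2}+\bar a_+e^{i\theta_2})
\]
is real for all $\theta_2$. This is false, since $(\rho_--\rho_+)a_-a_+\ne0$. Hence $c_*=0$, then $c=0$, and $f=0$.
\end{proof}

\begin{lem}\label{gap}
There are $c,B>0$ such that $|\rho+\nu\cdot\omega|\ge c|\nu|^{-B}$ for every $\nu\in\Z^2\setminus\{0\}$ and every sum $\rho$ of at most six numbers $\pm\omega_k$ with $k\ge3$.
\end{lem}
\begin{proof}
Consider $S=n_0\kappa+\sum_{i\le8}n_i\omega_{k_i}$, where the $k_i$ are distinct, $(n_i)_{i\ge1}\ne0$, and all the integers are bounded by $H\ge2$. The product of these expressions over all signs of the $\omega_{k_i}$ is an integer polynomial in $\kappa$ of bounded degree and height at most $H^C$. It is nonzero, because the functions $\omega_{k_i}$ of $\kappa$ have distinct branch points. Since $L$ is Diophantine, $|S|\ge H^{-B_0}$ for some $B_0$.

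Now let $H_0=10|\nu|$ and $H_{i+1}=(100H_i)^{B_0+1}$. For some $i\le6$, no index occurring in $\rho$ lies in $(H_i,H_{i+1}]$. Replace $\omega_k$ by $\kappa k$ whenever $k>H_{i+1}$. This costs at most $6/H_{i+1}$ and leaves an expression $S$. If $|n_0|>100H_i$, then $|S|\ge1$. Otherwise $|S|\ge(100H_i)^{-B_0}$. The lemma follows.
\end{proof}

\subsection{Scales and norms}
Let $\gamma=(1+\sqrt5)/2$. The construction is divided into stages, labelled by a large integer $\ell$. At stage $\ell$ we use the parameters
\[
p=\gamma^\ell/\sqrt5,\qquad K=p^\varepsilon,\qquad \delta=K^{-A},\qquad T\in[K^A,2K^A],\qquad J=K^{A^2}.
\]
We choose first $A$ large, then $\varepsilon$ small, and finally $\ell\ge\ell_0$ with $\ell_0$ large. Constants $C$ never depend on $\ell$. When they appear as exponents, they depend only on $\kappa$. We may thus assume
\begin{equation}\label{scales}
K^C\delta\ll1,\qquad T^CJ^{-1/2}\ll\delta^2,\qquad J^C\ll p^{1/100}.
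\end{equation}
A quantity is \emph{negligible} if it is $O(p^{-100})$.

For $\lambda\in\Z[\gamma]$, with Galois conjugate $\lambda^*$, define the integer
\[
[\lambda]=\big(\gamma^\ell\lambda-(\gamma^*)^\ell\lambda^*\big)/\sqrt5=p\lambda+O(|\lambda^*|/p).
\]
Then $P=[\gamma]$, $Q=[1]$ and $R=[\gamma^{-1}]$ are consecutive Fibonacci numbers, and $P=Q+R$. Fix $b=1/100$. Given $\beta\in[b,\gamma b]$, the \emph{cost} of a representation $k=[\lambda]+j$, with $j\in\Z$, is $\beta|\lambda|+b|\lambda^*|+|j|$. Let $d(k)$ be the least cost.

Since $|\lambda\lambda^*|\ge1$ for $\lambda\ne0$, a representation of cost $O(K)$ is unique, and it has either $\lambda=0$ or $p/K\lesssim|k|\lesssim Kp$. The set $\mathcal U$ of $k\ge1$ such that $d(k)<2K$ for $\beta=b$ has $O(K^3)$ elements. A \emph{carrier} is a positive integer $k=[\lambda]$ of cost less than $2K$.

We use two even and submultiplicative weights. The first is $w(k)=e^{\min(K,d(k))}$. The second, $\widehat w(k)$, is the smallest of the following numbers: $p^{1/2}e^K$; the values $e^{\rm cost}$ over representations with $j=0$; and the values $p^{1/2}e^{\rm cost}$ over representations with $j\ne0$. Set
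\[
W_k=p^{1/2}\widehat w(k)\max(1,k/p^2)^{1/2},\qquad \|z\|^2=\sum_kW_k^2|z_k|^2 .
\]
Subscripts will indicate the part of the sum that is kept. In particular $\|z\|_{\rm low}$ refers to $3\le k\le J$. Note that $p^{1/2}w\ge\widehat w\ge w$, and that $\widehat w=p^{1/2}w$ except at carriers.

Let $\mathcal A$ be the Wiener algebra with weight $w$, and put
\[
|V|=\|v\|_{\mathcal A}+\|D^{-1}\dot v\|_{\mathcal A}\asymp\sum w(k)k^{-1/2}|z_k|,\qquad
|V|_+=\|Dv\|_{\mathcal A}+\|\dot v\|_{\mathcal A}\asymp\sum w(k)k^{1/2}|z_k|.
\]
We also write $|z|$ and $|z|_+$. The definitions and the Cauchy-Schwarz inequality give
\begin{gather}
|z|\le K^Cp^{-1}\|z\|,\qquad \|z\|_{k\ge j}\le Cpj^{-1/2}|z|_+\quad(1\le j\le p^2),\label{norms}\\
W_k\le Cp^{-1/2}W_lW_{l'}\ \text{ for triads $(k,l,l')$ with }l\le p^2,\qquad W_k\le CkW_{k\pm1}.\label{subm}
\end{gather}
We call $z$ \emph{admissible} if
\begin{equation}\label{adm}
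\|z\|\le C_0,\qquad C_0^{-1}\le p^2I_1,\,p^2I_2\le C_0,\qquad \|z\|_{\rm low}\le p^{-1/5},
\end{equation}
where $C_0$ is a large constant depending on $\kappa$ and $E$. For such $z$ we have $|X|_+\le K^Cp^{-2}$.

\begin{lem}\label{mel}
If $z$ is admissible, then $|M-M_0|\le p^{-19/6}$ for $|\operatorname{Im}\tau|\le\frac12$. Consequently, each real zero of $M_0$ is within $Cp^{-1/6}$ of a real zero of $M$, and $|\partial_\tau M|\ge cp^{-3}$ at the real zeros of $M$.
\end{lem}
\begin{proof}
We have $|\Omega c|e^{|\Omega|/2}\le C/j$, where $j$ is the smallest index. So the triads of carriers contribute at most $K^Cp^{-4}$. Every other triad except $(1,1,2)$ contains an index $k\ge3$ that is not a carrier. The sum of $k^{-1/2}|z_k|$ over such indices is at most $K^Cp^{-6/5}$ for $k\le J$, at most $K^Cp^{-3/2}$ for $k>J$ with $d(k)<2K$, and negligible for the rest. This gives the bound. The last assertions follow from transversality, since $|z_1|^2|z_2|\asymp p^{-3}$.
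\end{proof}

We now fix $T$. Write $\Psi_k=\psi_k-\psi_{k-1}-\psi_1$.

\begin{lem}\label{chooseT}
One can choose $T\in[K^A,2K^A]$ so that the following numbers are at distance at least $p^{-1/10}$ from $2\pi\Z$:
\begin{enumerate}
\item $\Psi$, for each slow monomial with smallest index at most $4K^{2A}$ and another index in $\mathcal U$;
\item $\Psi_k-\Psi_j$, for $3\le j\le J$ and $k\ge3$ with $k\ne j$.
\end{enumerate}
\end{lem}
\begin{proof}
Each number is an affine function of $T$ whose slope is at least $J^{-C}$ in modulus. This follows from \eqref{slow} and from the strict concavity of $k\mapsto\omega_k$. Requiring the distance $2p^{-1/10}$ thus excludes a set of measure at most $J^Cp^{-1/10}$. In (2) it suffices to consider $k\le k_*=\lceil p^{1/15}\rceil$, because $\Psi_k-\Psi_{k_*}=O(Tp^{-2/15})$ for larger $k$. The total excluded measure is at most $J^Cp^{-1/30}\ll1$.
\end{proof}

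\section{Existence of homoclinic excursions}\label{loops}

In order to concatenate excursions, we keep the unstable coordinate $y+\dot y$ free. A \emph{disc} is a holomorphic map $\su\mapsto(y,\dot y,V)$ on $|\su|\le p^{-3/2}$, real for real $\su$, such that $|V(0)|_+<\infty$ and
\[
y+\dot y=\su,\qquad |y-\dot y|\le p^{-7/4},\qquad |V(\su)-V(0)|_+\le p^{-11/4}.
\]
Its \emph{state} is the sequence $z$ of coordinates of $V(0)$. Let $Z$ be the set of zeros of $M(\cdot,z)$ in $[T/4,3T/4]$.

\begin{prop}\label{loop}
Consider a disc with admissible state $z$, and let $\tau_*\in Z$ and $\sigma=\pm1$. There is a holomorphic family of solutions on $[0,T]$, indexed by $|\su'|\le10p^{-3/2}$ and real for real $\su'$, which start on the disc and satisfy
\begin{gather*}
(y+\dot y)(T)=\su',\qquad |(y-\dot y)(T)|\le K^Cp^{-2},\qquad |V(T)-V'|_+\le T^Cp^{-3},\\
\|y-\sigma h(\cdot-\tau_*)\|_{C^1}\le p^{-1/2},\qquad \sup_t|V(t)|\le K^Cp^{-1}.
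\end{gather*}
Here $V'$ has coordinates $e^{-i\psi_k}(z_k+\sigma X_k(\tau_*,z))$.
\end{prop}

In particular the endpoints form a new disc. This remains true if $w$ is then increased by a bounded factor, or if $\ell$ is replaced by $\ell-1$ and $w$ does not increase.

\begin{proof}
Let $r=K^Cp^{-1}$ bound $|V|$ on the disc, and write $\mathsf s(\su)$ for $y-\dot y$. By Cauchy's estimates, on the half disc $\mathsf s$ and $V$ have Lipschitz constants $Cp^{-1/4}$ and $Cp^{-5/4}$, the latter in $|\cdot|_+$.

\medskip\noindent\textbf{Step 1: An auxiliary problem.} Let $\tau$ be complex with $|\tau-\tau_*|\le c$, and write $h$ for $h(t-\tau)$. We look for
\[
y=\sigma h+e+\eta,\qquad e=\tfrac12\mathsf s(\su)e^{-t}+\tfrac12\su'e^{t-T},
\]
where $\su:=(y+\dot y)(0)$ is an affine function of $\eta$ that does not involve $\mathsf s$. Given $\eta$, let $v$ solve \eqref{eqv} with data $V(\su)$. We require
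\begin{gather*}
\ddot\eta-\eta+3h^2\eta=F+\mathsf m\dot h,\qquad \int_0^T\eta\dot h\,dt=0,\\
(\eta-\dot\eta)(0)=-\sigma(h-\dot h)(0),\qquad(\eta+\dot\eta)(T)=-\sigma(h+\dot h)(T),
\end{gather*}
where $\mathsf m$ is an unknown scalar and
\[
F=-3h^2e-3\sigma h(e+\eta)^2-(e+\eta)^3-3y\av{v^2}-\av{v^3}.
\]
If $\mathsf m=0$, this gives a solution of \eqref{eqy}--\eqref{eqv} with the desired boundary values.

The linear problem for $(\eta,\mathsf m)$ is uniquely solvable, with bounds in the uniform norms that do not depend on $T$. Indeed, on $\R$ the operator $\partial_t^2-1+3h^2$ is Fredholm with kernel spanned by $\dot h$. The boundary values are adjusted with $e^{-t}$ and $e^{t-T}$, up to exponentially small errors, and complex $\tau$ is a small perturbation.

Suppose $\|\eta\|_{C^1}\le p^{-7/4}$. Then $\int|y|^2\le C$, so Gronwall's inequality in $\mathcal A$ shows that $|V(t)|\le Cr$ and that $v$ is $Cr$-Lipschitz in $\eta$. Since $|he|\le Ce^{-T/4}$, we get $|F|\le Cr^2$, and $F$ is $O(p^{-1})$-Lipschitz in $\eta$. The contraction principle gives a solution with $\|\eta\|_{C^1}\le Cr^2$, holomorphic in $(\tau,\su')$. In particular $|\su|\le Cr^2$, so $|V(\su)-V(0)|_+\le p^{-3}$.

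\medskip\noindent\textbf{Step 2: Expansion of $v$.} Let $v_2$ solve $\ddot v_2+D^2v_2+3h^2v_2=-3h(v_1^2)^\perp$ and vanish at $-\infty$. The terms of \eqref{eqv} not accounted for by $v_1+\sigma v_2$ have size $CTr^3$ in $L^1([0,T];\mathcal A)$. By Duhamel's formula,
\[
|V-V_1-\sigma V_2|_+\le CTr^3\quad\text{on }[0,T],\qquad V_i:=(v_i,\dot v_i).
\]
For real $\tau$, variation of constants shows that $(V_1+\sigma V_2)(T)$ has coordinates $e^{-i\psi_k}(z_k+\sigma X_k(\tau,z))$, up to exponentially small terms. The same formula holds for complex $\tau$ after analytic continuation.

\medskip\noindent\textbf{Step 3: The reduced equation.} Multiplying the equation for $\eta$ by $\dot h$ gives
\[
\mathsf m\int\dot h^2=3\sigma\int h\dot h\av{v_1^2}+\int\big(6h\dot h\av{v_1v_2}+\dot h\av{v_1^3}\big)+O(Tr^4),
\]
with integrals over $\R$. Let $\mathcal Q(f,g)=\frac12\av{\dot f\dot g+Df\,Dg+3h^2fg}$. The first integrand $3h\dot h\av{v_1^2}$ is the derivative of $\mathcal Q(v_1,v_1)$. Its integral vanishes, because there is no reflection. Next,
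\[
2\tfrac d{dt}\mathcal Q(v_1,v_2)=6h\dot h\av{v_1v_2}-h\tfrac d{dt}\av{v_1^3}.
\]
So the second integral is the limit of $2\mathcal Q(v_1,v_2)$ at $+\infty$, which is $M(\tau,z)$.

By Lemma \ref{mel} and Rouch\'e's theorem, $\mathsf m$ has exactly one zero $\tau(\su')$ near $\tau_*$. It is holomorphic, real for real $\su'$, and satisfies $|\tau-\tau_*|\le T^Cp^{-1}$. Replacing $\tau$ by $\tau_*$ in Step 2 costs $T^Cp^{-3}$, which completes the proof.
\end{proof}

\section{Choice of the excursions}\label{choice}

The time of an excursion must belong to $Z$. We now show that, on average, this constraint is felt only by the modes $1$ and $2$. Let
\[
\mathcal I_i=\{t:|t-T/2|\le(\tfrac18+10^{-4}i)T\}.
\]

\begin{prop}\label{control}
Let $z$ be admissible, and let $g$ be a real function supported in $\mathcal I_0$ with $\int|g|\le T^{-3}$. There is a random variable $(\tau,\sigma)\in Z\times\{\pm1\}$ such that
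\[
\mathbb E\,\sigma X_k(\tau,z)=\int X_k(t,z)g(t)\,dt\quad(k\ge3),\qquad \mathbb E\,\sigma N(\tau,z)=-T^{-3}p^{-1}(I_1-I_2),
\]
up to negligible errors. In the first identity the error is measured in $|\cdot|_+$.
\end{prop}

The proof rests on a sampling inequality. Let $\Lambda=\log^2p$, and let $\mathcal R$ be the set of sums of at most three numbers $\pm\omega_k$, $k\ge3$, that lie in $[-2\Lambda,2\Lambda]$. We include the empty sum. Consider the functions
\[
F(t)=\sum_{\nu\in\mathcal N\cup\{*\}}e_\nu(\theta(t))F_\nu(t),\qquad F_\nu(t)=\sum_{\rho\in\mathcal R}F_{\nu,\rho}e^{i\rho t},\qquad \|F\|_1=\sum|F_{\nu,\rho}|.
\]

\begin{lem}\label{sampling}
We have $\max_\nu\sup_{\mathcal I_0}|F_\nu|\le2T^2\max_Z|F|+Cp^{-100}\|F\|_1$.
\end{lem}
\begin{proof}
Normalize $\|F\|_1=1$. Take $\chi\in C_c^\infty(-10^{-5},10^{-5})$ with $\chi(0)=1$. Let $U$ be the $T^{-1/2}$-neighborhood of $\mathcal R$, and set
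\[
\Phi(t)=\frac{\chi(t/T)}{2\pi}\int_Ue^{-i\rho t}\,d\rho .
\]
Then $|\Phi|+|\Phi'|\le C\Lambda^2$, and $\widetilde\Phi(\rho):=\int\Phi(t)e^{i\rho t}dt$ is bounded. For every $q$ we have $\widetilde\Phi=1+O(T^{-q})$ on $\mathcal R$, and $|\widetilde\Phi(\rho)|\le C_q(T\operatorname{dist}(\rho,U))^{-q}$.

Let $\delta_0$ be the Dirac mass. By Lemma \ref{indep} there are smooth functions $\varphi_\nu$ on $\T^2$ such that the measure $\varphi_\nu e_{\nu'}\delta_0(m)$ has mean $1$ if $\nu=\nu'$ and mean $0$ otherwise. Its Fourier coefficients satisfy
\[
|c_n|\le C_q(1+|n\cdot\omega|)^q|n|^{-q},\qquad n\in\Z^2\setminus\{0\}.
\]
To see this, write $\Gamma$ locally as a graph over the direction orthogonal to $\omega$ and integrate by parts. Hence the Fourier series may be restricted to the line $\theta(t)$. We claim that, up to a negligible error,
\begin{equation}\label{repro}
F_\nu(t_0)=\int\Phi(t-t_0)\,\varphi_\nu(\theta(t))\,F(t)\,\delta_0(m(\theta(t)))\,dt .
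\end{equation}
The terms with $n=0$ give the left side. The others are bounded by $|c_n\widetilde\Phi(\rho+n\cdot\omega)|$ with $\rho\in\mathcal R$. If $|n|\le T^{1/4B}$, Lemma \ref{gap} gives $\operatorname{dist}(\rho+n\cdot\omega,U)\ge cT^{-1/4}$, so these terms are negligible. If $|n|>T^{1/4B}$, we use $|\widetilde\Phi(\rho+n\cdot\omega)|\le C_q\Lambda^q(1+|n\cdot\omega|)^{-q}$. These terms add up to at most $C_q\Lambda^q\sum_{|n|>T^{1/4B}}|n|^{-q}$, which is negligible for large $q$. This proves the claim.

The right side of \eqref{repro} is a sum over $O(T)$ zeros of $M_0$. By Lemma \ref{mel}, moving them to points of $Z$ changes each value of $F$ by at most $Cp^{-1/6}\sup|F'|$. Moreover, $F_\nu'(t_0)=-\int\Phi'(t-t_0)F_\nu(t)dt$ up to a negligible error. Therefore $S_i:=\max_\nu\sup_{\mathcal I_i}|F_\nu|$ satisfies, for $i<700$,
\[
S_i\le T^2\max_Z|F|+p^{-1/7}S_{i+1}+Cp^{-100}.
\]
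Since $S_{700}\le1$, the lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{control}]
Define the real number $\varsigma$ by
\[
|z_1|^2|z_2|\,\varsigma=-T^{-3}p^{-1}(I_1-I_2)-\int(N-N_0)g\,dt .
\]
By Lemma \ref{coef} and \eqref{adm}, and the estimates in the proof of Lemma \ref{mel}, we have $|N-N_0|\le K^Cp^{-16/5}$. Here we used that every monomial of $N-N_0$ contains the index $1$ or $2$. Thus $|\varsigma|\le CT^{-3}$. By Lemma \ref{sampling}, the functional
\[
F\mapsto\varsigma F_*(T/2)+\sum_{\nu\in\mathcal N}\int e_\nu(\theta(t))F_\nu(t)g(t)\,dt
\]
is bounded by $CT^{-1}\max_Z|F|+Cp^{-100}\|F\|_1$. By the Hahn-Banach theorem it equals $\sum_{\tau\in Z}\mu(\tau)F(\tau)+O(p^{-100})\|F\|_1$, where $\sum|\mu|\le CT^{-1}\le1$. Taking real parts, we may assume that $\mu$ is real.

Choose $(\tau,\operatorname{sgn}\mu(\tau))$ with probability $|\mu(\tau)|$. With the remaining probability, choose a fixed point of $Z$ and a fair sign. All frequencies in $N-N_0$ and in $X_k$, $k\ge3$, have the form \eqref{clock}. Those with $|\Omega|>\Lambda$ have negligible coefficients by Lemma \ref{coef}. The two identities follow.
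\end{proof}

\section{One stage of the cascade}\label{stage}

We call the modes $P$ and $Q$ \emph{strong}. The mode $R$ joins them in the last two gates defined below. Let $\|z\|_{\rm err}$ be the norm over all $k>J$ that are not strong, and put
\[
\Delta=\omega_1I_1+\omega_2I_2-\sum_{k\in\{P,Q,R\}}\frac{I_k}{2\kappa k}.
\]
A state is \emph{prepared at stage $\ell$} if, with $\beta=b$ and strong modes $P,Q$,
\begin{equation}\label{prep}
\begin{gathered}
|\kappa(PI_P+QI_Q)-E|\le\delta,\qquad \tfrac13\le I_Q/I_P\le1,\qquad p^2|I_1-I_2|\le\delta,\qquad p^2|\Delta|\le\delta,\\
\|z\|_{\rm low}\le\tfrac12p^{-1/5},\qquad \|z\|_{\rm err}\le\delta .
\end{gathered}
\end{equation}
Such a state is admissible. Let $n_*=\lceil p^2T^4\rceil$ and $m_*=\lceil pJ^2\rceil$.

\begin{prop}\label{main}
From any disc whose state is prepared at stage $\ell$, some sequence of $\lfloor K^5\rfloor n_*$ applications of Proposition \ref{loop} leads to a disc whose state is prepared at stage $\ell-1$. All intermediate states are admissible and satisfy $I_P+I_Q+I_R\ge c/p$.
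\end{prop}

\subsection{The controls}
Let $z^n$ be the state after $n$ steps, and put $\zeta^n_k=e^{in\psi_k}z^n_k$. In these variables each monomial carries the factor $e^{-i(n\Psi+\Omega\tau)}$. When a monomial contributes to $X_k$, we call $k$ its \emph{output} and the other two indices its \emph{inputs}.

Fix $\chi_0\ge0$ smooth, supported in $[\frac38,\frac58]$ and of integral one, and let $\chi_T=T^{-1}\chi_0(\cdot/T)$. A \emph{gate} on the triad $(l,l',l+l')$, where $l\ne l'$, is a run of steps with control
\[
2\chi_T(\tau)\operatorname{Re}\big(a_ne^{-i(n\Psi_0+\Omega_0\tau)}\big),\qquad \Omega_0=\omega_{l+l'}-\omega_l-\omega_{l'},\quad\Psi_0=\psi_{l+l'}-\psi_l-\psi_{l'}.
\]
Integration against this control multiplies a monomial by
\begin{equation}\label{mult}
a_ne^{-in(\Psi+\Psi_0)}\widehat\chi_T(\Omega+\Omega_0)+\bar a_ne^{-in(\Psi-\Psi_0)}\widehat\chi_T(\Omega-\Omega_0).
\end{equation}
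The \emph{target} terms are the non-oscillating terms on the chosen triad. They produce the increments
\begin{equation}\label{three}
B_n\zeta_l\zeta_{l'},\qquad -\bar B_n\bar\zeta_{l'}\zeta_{l+l'},\qquad-\bar B_n\bar\zeta_l\zeta_{l+l'}
\end{equation}
of $\zeta_{l+l'}$, $\zeta_l$ and $\zeta_{l'}$, respectively. By Lemma \ref{coef}, $B_n/a_n$ is a constant of modulus comparable to $(ll'(l+l'))^{-1/2}$.

If $B_n\zeta_{l'}$ is constant, \eqref{three} is the Euler scheme of a rotation of $(\zeta_{l+l'},\zeta_l)$. Given the initial values, we can choose this constant so that the total angle is at most $\pi/2$ and the exact rotation brings $\zeta_{l+l'}$ to zero. We then say that the gate \emph{moves $l+l'$ into $l$}.

We run two schedules at the same time. Their parameters are chosen from the state at the beginning of each gate.

\medskip\noindent\textbf{Low gates.} A \emph{sweep} begins at each multiple of $\lfloor p^{3/2}\rfloor$ steps, starting with $n=0$. For $j=\lfloor J\rfloor,\dots,4$ it moves $j$ into $j-1$, using the triad $(1,j-1,j)$ with $a_n\zeta^n_1$ constant. It then uses $(1,2,3)$, with $a_n\zeta_1^n\zeta_2^n$ constant, to bring $\zeta_3$ linearly to zero. Each gate lasts $m_*$ steps, so $|a_n|\le C/J$. Between sweeps the low control is zero.

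\medskip\noindent\textbf{High gates.} There are $\lfloor K^5\rfloor$ consecutive gates, each with $n_*$ steps and constant $a_n=a$.
\begin{enumerate}
\item We first perform $\lceil K\rceil$ \emph{rounds}. In a round we take, in decreasing order, all $k=[\lambda]+j$ with cost less than $2K$ and $\lambda\ge4$. We move $k$ into $k-P$, regarding $\zeta_P$ as frozen. After the round we increase $\beta$ by $(\gamma-1)b/\lceil K\rceil$. This takes $O(K^4)$ gates, and $|a|\le CKp^2/n_*$.
\item All remaining gates except the last two have $a=0$.
\item The last two gates use the triad $(R,Q,P)$, with $|a|\le Cp^2/n_*$. They are specified in Lemma \ref{high}.
\end{enumerate}

At step $n$ we apply Proposition \ref{control} to the sum of the two controls, and then Proposition \ref{loop}. We stop the process as soon as the state is not admissible or $\|z\|_{\rm err}>K\delta$. All estimates below hold up to and including that step. We will see that, with positive probability, it never occurs.

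\subsection{Error estimates}
For $k\ge3$ write
\[
\zeta^{n+1}-\zeta^n=\mathsf L_n+\mathsf H_n+\mathsf e_n .
\]
Here $\mathsf L_n$ consists of the target terms of the low gate. The term $\mathsf H_n$ is the contribution of the high control through the slow monomials that have all indices at least $p/4$ and an input $l$ with $d(l)<K$.

\begin{lem}\label{errors}
With probability $1-o(1)$ the following hold. For every run of $m$ consecutive steps within one high gate, and for $j\in\{3,J\}$,
\begin{equation}\label{err}
\Big\|\sum\mathsf e_n\Big\|_{k\ge j}\le T^Cj^{-1/2}\big(m^{1/2}p^{-1}+mp^{-2}\big)+J^Cp^{-1/4}.
\end{equation}
Moreover, $Y_n=p^2(I_1-I_2)(z^n)$ satisfies $|Y_n|\le(1-T^{-3}p^{-1})^n\delta+p^{-1/3}$.
\end{lem}
\begin{proof}
\textbf{Random errors.} By Propositions \ref{loop} and \ref{control}, the increment of $\zeta$ differs from the integral against the control by two terms. One is a martingale difference of size $K^Cp^{-2}$, and the other a remainder of size $T^Cp^{-3}$, both in $|\cdot|_+$.

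We use the Azuma inequality in Hilbert spaces \cite[Theorem 3.5]{Pi}. It states that a sum of martingale differences bounded by constants $b_n$ exceeds $K(\sum b_n^2)^{1/2}$ in norm with probability at most $2e^{-K^2/2}$. There are fewer than $p^6$ runs. So a union bound and \eqref{norms} give the first term in \eqref{err}.

In the same way, $Y_{n+1}-(1-T^{-3}p^{-1})Y_n$ is a martingale difference of size $K^Cp^{-1}$ plus $O(T^Cp^{-2})$. Solving this recursion and applying the same inequality gives the bound on $Y_n$.

It remains to estimate oscillating terms. We use summation by parts in the form
\begin{equation}\label{abel}
\Big\|\Big(\sum_ne^{in\varpi_k}c_kf^n_k\Big)_k\Big\|_{\ell^2}\le\sup_k\frac{C|c_k|}{\operatorname{dist}(\varpi_k,2\pi\Z)}\Big(\sup_n\|f^n\|_{\ell^2}+\sum_n\|f^{n+1}-f^n\|_{\ell^2}\Big),
\end{equation}
together with the consequence of \eqref{norms}
\begin{equation}\label{tv}
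\|\zeta^{n+1}-\zeta^n\|_{k\ge j}\le K^Cp^{-1}j^{-1/2}.
\end{equation}

\medskip\noindent\textbf{The high control.} Here $|\Omega_0|\le C/p$. Monomials that are not slow, or whose smallest index $j$ is at most $T^{1/2}$, are negligible because $\widehat\chi_T$ decays rapidly. Those in which both inputs have $w=e^K$ contribute at most $e^{-K}$ in $|\cdot|_+$, and are negligible too.

All other monomials have an input $l$ with $d(l)<K$ and $l\ge p/K^C$. There are $O(K^3)$ such $l$. For fixed $l$ and fixed signs, the output $k$ determines the other input $l'$. By \eqref{subm}, in the variables $W_k\zeta_k$ the coefficient is at most
\begin{equation}\label{size}
C|a|\,p^{-1/2}(kll')^{-1/2}\le K^Cp^{-3/2}j^{-1/2}.
\end{equation}
Outside $\mathsf H_n$ we have $j<p/4$. All our high gates have $|G|\le(2+o(1))/p$. So the distance from $\Psi\pm\Psi_0$ to $2\pi\Z$ is at least $c/j$ if $j>T^2$, by \eqref{slow}. It is at least $\frac12p^{-1/10}$ if $j\le T^2$, by Lemma \ref{chooseT}(1).

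Now apply \eqref{abel} and \eqref{tv}. For $j\le p^{1/2}$, the first factor is at most $K^Cp^{-5/4}$ and the variation is at most $T^Cp$. For $j>p^{1/2}$, they are at most $K^Cp^{-1}$ and $T^Cp^{3/4}$. In both cases the error is at most $T^Cp^{-1/4}$.

\medskip\noindent\textbf{The low control.} Consider the gate on $(1,j-1,j)$. Only the monomials with $|\Omega\pm\Omega_0|\le T^{-1/2}$ matter. By Lemma \ref{gap}, they have the same $\nu$ in \eqref{clock} as a target monomial. For $j=3$ this leaves only the target. For $j\ge4$ it leaves the slow monomials on the triads $(1,k-1,k)$, $k\ge4$.

Since $a_n\zeta_1^n$ is constant, those with $k\ne j$ act linearly on $\zeta$. Their coefficients in the variables $W_k\zeta_k$ are at most $C/p$ by \eqref{subm}, and their phases are $\pm n(\Psi_k-\Psi_j)$. By Lemma \ref{chooseT}(2), \eqref{abel} and \eqref{tv}, one low gate contributes at most $J^Cp^{-9/10}$. A high gate meets at most $J^Cp^{1/2}$ low gates, and \eqref{err} follows.
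\end{proof}

From now on we fix an outcome for which Lemma \ref{errors} holds.

\begin{lem}\label{low}
We have $\|z\|_{\rm low}\le\frac34p^{-1/5}$ throughout, and $\|z\|_{\rm low}\le J^Cp^{-1/4}$ after the first sweep.
\end{lem}
\begin{proof}
For $k\le J$ the weight $W_k$ does not depend on $\beta$, and $W_{k-1}\le W_k\le eW_{k-1}$. So the exact rotations do not increase $\|z\|_{\rm low}$, and an exact sweep brings it to zero. Over at most $2p^{3/2}$ steps, the partial sums of $\mathsf e_n$ are at most $J^Cp^{-1/4}$ by \eqref{err}. By Gronwall's inequality, each low gate differs from the exact one by at most $J^Cp^{-1/4}$. A sweep has fewer than $J$ gates, and the lemma follows.
\end{proof}

\begin{lem}\label{high}
The last two gates can be chosen so that the following hold.
\begin{enumerate}
\item Throughout, $\|z\|_{\rm err}\le C\delta$, and $\kappa\sum_{\rm strong}kI_k$ varies by at most $K^C\delta^2$.
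\item The final state satisfies the first, second and last conditions of \eqref{prep} at stage $\ell-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider one high gate and the modes $k>J$. By \eqref{err} and \eqref{scales}, the partial sums of $\mathsf e_n$ are at most $\delta^2$. By \eqref{size}, $\|\mathsf H_n\|\le K^C/n_*$. Hence $\zeta^n$ is within $\delta^2$ of a sequence of total variation at most $K^C$.

The terms of $\mathsf H_n$ with no strong input add up to at most $K^C\delta^2$. The same holds for the terms with
\begin{equation}\label{detune}
|\Psi\pm\Psi_0|\ge cp^{-2}K^{-3},
\end{equation}
where the sign is that of the corresponding term in \eqref{mult}. Indeed, these phases are $O(T/p)$. Replacing $\zeta^n$ by the sequence of bounded variation costs $K^C\delta^2$, and \eqref{abel} then gives $K^Cp^2/n_*\le K^C\delta^2$. By \eqref{slow}, condition \eqref{detune} holds whenever $|G|$ differs from the target value $G_0>0$ by at least $cp^{-2}K^{-3}$.

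\medskip\noindent\textbf{Step 1: The rounds.} The target triad is $(l,P,l+P)$, with $1.4P\le l\le CKp$. Thus
\[
G_0=\frac1P+\frac1l-\frac1{l+P}\le\frac{1.3}P .
\]
A triad containing $Q$ has $|G|\ge1/Q\ge1.6/P$. A triad whose largest index is $P$ has $|G|\ge2/P$. For the triads $(l',P,l'+P)$, the value $|G|$ is strictly decreasing in $l'$, with gaps at least $cp^{-2}K^{-3}$ next to $l'=l$. So only the target terms with input $P$ remain. Up to an error $K^C\delta^2$, the gate moves $k=l+P$ into $l$ and leaves all other modes above $J$ unchanged.

Subtracting $P$ replaces $\lambda$ by $\lambda-\gamma$ and keeps $j$. The cost decreases by at least $\beta\gamma-b/\gamma>0$, so $W_{k-P}\le W_k\le CW_{k-P}$. Hence the exact rotations do not increase $\|z\|_{\rm err}$. At the end of a round, the modes treated in it have total norm at most $K^C\delta^2$.

Increasing $\beta$ by $\beta'$ multiplies their weights by a bounded factor. It multiplies all other weights by at most $e^{4\beta'}$. After the last round we therefore have $\beta=\gamma b$ and
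\[
\|z\|_{\rm err}\le e^{4b}\delta+K^C\delta^2\le1.05\,\delta .
\]
The strong amplitudes have changed by at most $K^C\delta^2$ in norm.

\medskip\noindent\textbf{Step 2: Resonances of the last two gates.} Now $pG_0=2+O(p^{-2})$. Let $\mathcal B=\{k:d(k)\ge2K\}$. We claim that every non-target term with a strong input satisfies \eqref{detune}, unless its other two indices both lie in $\mathcal B$.

Write the strong input as $[\mu]$, with $\mu\in\{\gamma^{-1},1,\gamma\}$. The other indices are $|k|$ and $|k+[\mu]|$ for some $k\in\Z$. If one of them is outside $\mathcal B$, then $k=[\lambda]+j$ with cost $O(K)$. Since all indices are at least $p/4$, we get
\[
\pm pG=\mathcal G+\frac jp\,\partial_\lambda\mathcal G+O(K^Cp^{-2}),\qquad
\mathcal G=\frac1\lambda+\frac1\mu-\frac1{\lambda+\mu}=\frac1\mu\Big(1+\frac1{u(u+1)}\Big),
\]
where $u=\lambda/\mu\in\Z[\gamma]$.

If $|\mathcal G|\ne2$, then $u(u+1)(\mathcal G\mp2)$ is a nonzero algebraic integer whose conjugate is at most $K^C$. So $\big||\mathcal G|-2\big|\ge K^{-C}$, which is more than enough.

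If $\mathcal G=\pm2$, then $u(u+1)(\pm2\mu-1)=1$, so $\pm2\mu-1$ is a unit. For $\mu=\gamma^{-1},1,\gamma$, the possible values of $\pm2\mu-1$ are
\[
\{\gamma^{-3},-\sqrt5\},\qquad\{1,-3\},\qquad\{\sqrt5,-\gamma^3\}.
\]
So exactly one sign is possible for each $\mu$. The two roots $u$ and $-1-u$ then describe the same triad, which must be $(\gamma^{-1},1,\gamma)$. On this triad $\partial_\lambda\mathcal G=(\lambda+\mu)^{-2}-\lambda^{-2}\ne0$. Hence $j\ne0$ gives \eqref{detune}, while $j=0$ gives the target triad. This proves the claim.

Up to errors $K^C\delta^2$, the strong modes therefore obey \eqref{three}, and the other modes outside $\mathcal B$ are constant. The modes in $\mathcal B$ obey a linear system of norm $C/n_*$ per step. By Gronwall's inequality their norm stays below $C\delta$.

\medskip\noindent\textbf{Step 3: The transfer.} Consider the differential equation associated with \eqref{three}, with constant coefficient and $\zeta_R=0$ initially. It conserves $\sum kI_k$. After a change of phases and of time it reads
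\[
\dot r_P=-r_Qr_R,\qquad \dot r_R=r_Qr_P,\qquad \dot r_Q=r_Pr_R .
\]
The vector $(r_P,r_R)$ rotates with speed $r_Q\ge r_Q(0)$. So $r_P$ vanishes at a time at most $\pi/(2r_Q(0))$. At that time $(I_Q,I_R)$ equals the initial value of $(I_P+I_Q,I_P)$.

We choose the first of the two gates to cover exactly this time interval. The true initial value of $\zeta_R$ has norm $O(\delta)$. So the gate ends with $W_P|\zeta_P|\le C\delta$ and with $I_R/I_Q$ within $C\delta$ of $[\frac12,\frac34]$. In the last gate we take $n_*B_n=-\zeta_P/(\zeta_Q\zeta_R)$. This leaves $W_P|\zeta_P|\le K^C\delta^2$ and changes $\zeta_Q,\zeta_R$ by at most $K^C\delta^2$ in norm. Assertion (1) follows.

\medskip\noindent\textbf{Step 4: Change of stage.} The integer $[\lambda]$ of stage $\ell$ is the integer $[\gamma\lambda]$ of stage $\ell-1$. So the costs at stage $\ell-1$ with $\beta=b$ do not exceed those at stage $\ell$ with $\beta=\gamma b$. Thus $w$ and $\widehat w$ do not increase.

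Outside $\mathcal B$, the weight $W_k$ is multiplied by at most $\gamma^{-1/2}<0.79$. On $\mathcal B$ it is multiplied by at most $Ce^{-cK}$, since $K$ decreases by a fixed factor. The low modes that now exceed $J$ contribute at most $p^{-1/5}$. The new error norm is therefore at most $0.83\,\delta+o(\delta)$. Finally, the new value of $\delta$ is $\gamma^{A\varepsilon}\delta$, which absorbs the variation $K^C\delta^2$ in the first condition of \eqref{prep}. This proves (2).
\end{proof}

It remains to control the total energy of the modes $1$ and $2$. This requires more precision than Proposition \ref{loop} provides, and we obtain it from an almost conserved quantity.

\begin{lem}\label{reservoir}
During the stage, $\Delta$ varies by at most $K^C\delta^2p^{-2}$.
\end{lem}
\begin{proof}
Take the real solution that passes through the successive discs and ends at the center of the current one. By Proposition \ref{loop}, the modes outside $\mathcal U$ have Wiener norm at most $e^{-K}$ at all times. So $\mathbf x=(y,\dot y,(z_k)_{k\in\mathcal U})$ solves the truncated Hamiltonian system up to a negligible error, and it stays in a fixed ball.

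For $k=[\lambda]+j\in\mathcal U$, put $\pi_k=[\lambda]$. The truncated Hamiltonian is $\kappa\Pi+H_2+H_4$, where
\[
\Pi=\sum_{\mathcal U}\pi_kI_k,\qquad H_2=\tfrac12(\dot y^2-y^2)+\sum_{\mathcal U}(\omega_k-\kappa\pi_k)I_k,
\]
and $H_4$ is the truncation of $\frac14\av{\phi^4}$. There are $O(K^3)$ variables, and the coefficients of $H_2+H_4$ are $O(K)$.

The Poisson bracket with $\Pi$ multiplies a monomial of bounded degree by $i[\lambda]$, where $|\lambda|+|\lambda^*|\le CK$. This number is either zero or at least $cp/K$ in modulus. Hence each step of the Birkhoff normal form procedure with respect to $\kappa\Pi$ gains a factor $K^C/p$. After ten steps we obtain a canonical map $\Theta(\mathbf x)=\mathbf x+O(K^Cp^{-1}|\mathbf x|^3)$ that transforms the Hamiltonian into $\kappa\Pi+\mathcal Z+O(p^{-9})$, with the remainder measured in $C^1$. Here $\mathcal Z$ is a polynomial that commutes with $\Pi$, and
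\[
\mathcal Z=H_2+\overline H_4+O(K^Cp^{-1}|\mathbf x|^4),
\]
where $\overline H_4$ is the average of $H_4$ along the flow of $\Pi$.

The derivative of $\mathcal Z\circ\Theta^{-1}$ along the solution is $O(p^{-8})$, and the stage lasts less than $p^3$. At the times $nT$ we have $|\mathbf x|\le Cp^{-1/2}$ and $|\overline H_4|\le K^Cp^{-4}$. So $H_2$ varies by at most $K^Cp^{-3}$ between such times.

Finally, $H_2=\Delta+O(K^C\delta^2p^{-2})$ at these times. Indeed, if $j=0$, then $\omega_k-\kappa\pi_k=-(2\kappa k)^{-1}+O(k^{-3})=O(K/p)$ and $W_k\ge p^{1/2}$. If $j\ne0$, then $\omega_k-\kappa\pi_k=O(K)$ and $W_k\ge p$. We conclude by Lemmas \ref{low} and \ref{high}.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{main}]
By Lemma \ref{high}, $\sum_{\rm strong}I_k\asymp p^{-1}$. Lemmas \ref{errors} and \ref{reservoir} give $p^2(|I_1-I_2|+|\Delta|)\le3\delta$. Hence $I_1\asymp I_2\asymp p^{-2}$, with constants depending only on $\kappa$ and $E$. Together with Lemmas \ref{low} and \ref{high}, this strictly improves \eqref{adm} when $C_0$ is large, as well as the bound $\|z\|_{\rm err}\le K\delta$. So the process never stops.

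At the end, $p^2|I_1-I_2|\le2p^{-1/3}$ and $p^2|\Delta|\le\delta+K^C\delta^2$. Passing to stage $\ell-1$ changes the definition of $\Delta$ by $O(\delta^2p^{-2})$ and divides $p^2$ by $\gamma^2$. The remaining conditions in \eqref{prep} follow from Lemmas \ref{low} and \ref{high}.
\end{proof}

\section{Growth of Sobolev norms}\label{end}

\begin{proof}[Proof of Theorems \ref{MT1} and \ref{MT2}]
Stage $\ell$ lasts $\lfloor K^5\rfloor n_*T\asymp p^{1/\alpha}$, where
\[
1/\alpha=2+5(A+1)\varepsilon .
\]
Every sufficiently small $\varepsilon>0$ is allowed, so $\alpha$ is any number close enough to $\frac12$ from below. Let $t_\ell$ be the total duration of the stages $\ell_0+1,\dots,\ell$, and write $p_\ell$ for the value of $p$ at stage $\ell$. Then $t_\ell\asymp p_\ell^{1/\alpha}$.

\medskip\noindent\textbf{Step 1: Compactness.} For each $\ell_1>\ell_0$, choose a state prepared at stage $\ell_1$ and supported on the modes $1,2,P,Q$. Take the disc on which $V$ is constant and $y=\dot y$. Apply Proposition \ref{main} down to stage $\ell_0$, and take the real solution that ends at the center of the last disc. After reversing time, we obtain a solution on $[0,t_{\ell_1}]$ for which stage $\ell$ occupies $[t_{\ell-1},t_\ell]$.

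These solutions have bounded energy. As $\ell_1\to\infty$, a subsequence converges locally uniformly, and weakly in $H^1\times L^2$ at each time, to a finite energy solution $\phi$. The times $t_\ell$ and the weights do not depend on $\ell_1$. By Fatou's lemma, at the endpoints of all steps in stage $\ell$, the limit satisfies
\begin{equation}\label{lim}
\|z\|\le C,\qquad I_P+I_Q+I_R\ge c/p .
\end{equation}
At $t_\ell$ it satisfies \eqref{prep} up to errors tending to zero. At all times in the stage, $|V|\le K^C/p$, and $(y,\dot y)$ is within $Cp^{-1/2}$ of the orbits of $\pm h$. Also $\int y^2\le C$ over each step.

If $d(k)<K$, then $k\le Cp(1+d(k))$ and $W_k\ge p^{1/2}e^{d(k)}$. Otherwise $W_k^2\ge p^{-1}e^{2K}k$. Therefore, for every $s\ge1$,
\begin{equation}\label{split}
\sum_{d(k)<K}k^{2s-1}I_k\le C_sp^{2s-2}\|z\|^2,\qquad \sum_{d(k)\ge K}kI_k\le pe^{-2K}\|z\|^2 .
\end{equation}
Apply this with $s=1$ to the part of $z(t_\ell)$ outside the modes $1,2,P,Q$. We get $\mathcal E(\vec\phi)=\kappa(PI_P+QI_Q)(t_\ell)+o(1)$, and hence $\mathcal E(\vec\phi)=E$.

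The first two limits in Theorem \ref{MT2} are now clear. Since $|V|\to0$, each fixed mode of $V$ tends to zero, and the third limit follows from the conservation of energy.

\medskip\noindent\textbf{Step 2: Smoothness.} Fix $q\ge1$ and a stage $\ell$, and let $\Lambda=p_\ell^{12}$. Let $\mathsf M$ be the Fourier multiplier $\min(1+|k|,\Lambda)^q$, and put $Y(t)=\|\mathsf M\vec\phi(t)\|_{H^1\times L^2}$. The symbol is subadditive up to a constant $C_q$, and the energy bounds the Wiener norm of $\phi$. So the energy estimate gives
\[
|\dot Y|\le C_q\|\mathsf M\phi\|_{L^2}\le C_q\big(Y/t_\ell+t_\ell^q\big),
\]
where we have split the frequencies at $t_\ell$. By \eqref{lim} and \eqref{split}, $Y(t_\ell)\le C_qp_\ell^q$. Since $t_\ell\le p_\ell^3$, Gronwall's inequality gives $Y\le C_qp_\ell^{3q+3}\le C_q\Lambda^{q/2}$ on $[0,t_\ell]$. Thus the modes $k>\Lambda$ have $H^1\times L^2$ norm at most $C_q\Lambda^{-q/2}$ on this interval.

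This holds for all $q$ and all $\ell$, and the numbers $p_\ell^{12}$ form a geometric sequence. It follows that $\phi$ is smooth. It also follows that, on $[0,t_\ell]$, the modes $k>p_\ell^{12}$ have $H^s\times H^{s-1}$ norm at most $C_s$.

\medskip\noindent\textbf{Step 3: The growth rate.} Combine the last bound with \eqref{lim} and \eqref{split}. At the endpoints of the steps in stage $\ell$ we obtain
\[
\|V\|_{H^s\times H^{s-1}}\asymp p_\ell^{s-1}.
\]
Within a step, \eqref{eqv} and the tame product estimate show that the logarithm of this norm, computed with powers of $D$, varies by at most $C_s\int(y^2+\|v\|_{L^\infty}^2)\,dt\le C_s$. The same comparison therefore holds on all of $[t_{\ell-1},t_\ell]$. On that interval $p_\ell\asymp t^\alpha$ for large $\ell$, and $(y,\dot y)$ is bounded. This proves Theorem \ref{MT1} for large $t$. On bounded time intervals it follows from smoothness and from $E>0$.
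\end{proof}

\end{document}
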